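\documentclass[a4paper,10pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\ICS}{\mathcal{IC}}
\newcommand{\eps}{\varepsilon}
\newcommand{\git}{/\!\!/}
\newcommand{\db}{\bar\partial}
\newcommand{\ddb}{i\partial\bar\partial}
\DeclareMathOperator{\IH}{IH}
\DeclareMathOperator{\DT}{DT}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Bl}{Bl}
\DeclareMathOperator{\vol}{vol}

\title[$L^2$-cohomology vs.\ intersection cohomology of K\"ahler quotients]{$L^2$-cohomology versus intersection cohomology of singular K\"ahler quotients}
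\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the analogue of the Cheeger--Goresky--MacPherson conjecture, including its Hodge theoretic part, for the reduced metric on a compact K\"ahler quotient of a smooth manifold. The square integrable harmonic forms on the principal stratum compute the intersection cohomology of the quotient, split into types and satisfy hard Lefschetz. For projective quotients the resulting Hodge structure is Saito's. Nothing is assumed about the stabilizers. The theorem applies to quiver moduli, where the harmonic forms are counted by Donaldson--Thomas invariants. In the last part of the paper we show that it also applies to the natural metric on moduli of stable vector bundles of any rank and degree.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Around 1980, J.~Cheeger \cite{Ch1} found that the $L^2$-cohomology of a space with conical singularities and even dimensional strata is the intersection cohomology of M.~Goresky and R.~MacPherson. In \cite{CGM} the three authors conjectured the same for the Fubini--Study metric on the regular part of a projective variety. They also conjectured that the harmonic forms carry the usual K\"ahler package, that is, a Hodge decomposition and the hard Lefschetz theorem. The second part is a problem of its own, because on an incomplete manifold the K\"ahler identities say nothing about the domain of the Laplacian. For isolated singularities we refer to the work of T.~Ohsawa \cite{Oh} and of W.~Pardon and M.~Stern \cite{PS}, and for complex cones to \cite{Ch2} and \cite{BL}. Meanwhile M.~Saito \cite{Sa} constructed a Hodge structure on intersection cohomology by other means, which raises the further question whether harmonic forms reproduce it.

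Many singular varieties, and most classical moduli spaces, are quotients $X=M\git G$ of a K\"ahler manifold by a reductive group. Their natural metric is the one obtained by symplectic reduction. It lives on the principal stratum $X^\circ$, is incomplete as soon as $X^\circ\ne X$, and is in general not quasi-isometric to a Fubini--Study metric. The singularities can have any depth. The intersection cohomology of such quotients has been studied extensively (see \cite{Ki2}, \cite{KW}, \cite{MR}, \cite{MoR}). On the analytic side, R.~Sjamaar \cite{Sj1} computed the $L^2$-cohomology of orbit spaces of compact groups, and there are results on complete smooth hyperk\"ahler quotients \cite{Hi}, \cite{DR}.

This paper answers all three questions for the reduced metric. Write $\cH^k$ for the space of square integrable $k$-forms on $X^\circ$ which are closed and coclosed, and $\cH^{p,q}$ for the subspace of forms of type $(p,q)$. The remaining notation is explained in Sections 2 and 3.

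\begin{theorem}\label{main}
Let $X=M\git G$ be a compact K\"ahler quotient of dimension $n$. Equip $X^\circ$ with the reduced metric, or with any K\"ahler metric quasi-isometric to it.
\begin{enumerate}
\item The $L^2$ Stokes theorem holds on $X^\circ$, and there are canonical isomorphisms
\[ \cH^k\cong H^k_{(2)}(X^\circ)\cong \IH^k(X,\CC). \]
\item We have $\cH^k=\bigoplus_{p+q=k}\cH^{p,q}$, and the $k$-th power of the K\"ahler form maps $\cH^{n-k}$ isomorphically onto $\cH^{n+k}$.
\item If $X$ is a projective quotient, then $\cH^{p,q}$ corresponds under {\rm (1)} to the $(p,q)$-part of Saito's Hodge structure.
\end{enumerate}
\end{theorem}

Part (1) follows by Cheeger's method once the metric is known to be conical, which can also be extracted from the symplectic normal form of Sjamaar and Lerman \cite{SL}. Our main contribution is (2) and (3). We know of no earlier proof of these, even for the two families of examples below.

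In quiver quantum mechanics, BPS states are modelled by harmonic forms on a moduli space of quiver representations \cite{De}. For divisible dimension vectors this space is usually singular, and one expects the normalizable states to be counted by the integral Donaldson--Thomas invariants; compare \cite{LY}. S.~Meinhardt and M.~Reineke \cite{MR} identified these invariants with intersection cohomology. Together with their theorem, ours confirms the expectation for harmonic forms on the moduli space.

\begin{corollary}[Quiver moduli]\label{quiver}
Let $Q$ be an acyclic quiver with a generic stability condition, and let $d$ be the dimension vector of a stable representation. Give the moduli space of stable representations, of dimension $n$, the metric reduced from the flat one. Then $\cH^{p,q}=0$ for $p\neq q$, and
\[ \DT_d=\sum_p \dim\cH^{p,p}\cdot \LL^{p-n/2}, \]
where $\LL$ is the Lefschetz motive.
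\end{corollary}

The natural metric on a moduli space of vector bundles comes from an infinite dimensional reduction \cite{AB}. We show that it is nevertheless covered by Theorem \ref{main}.

\begin{corollary}[Vector bundles]\label{bundles}
Let $X$ be the moduli space of semistable vector bundles of any given rank and degree on a smooth projective curve of genus at least two. Then all conclusions of Theorem \ref{main} hold for the natural $L^2$-metric on the stable locus.
\end{corollary}

In particular, the dimensions of the spaces $\cH^{p,q}$ are the intersection Hodge numbers computed in \cite{MoR}.

Here is the plan of the paper. Section 2 fixes the notation for K\"ahler quotients and states the technical result on which everything rests, Theorem \ref{flat}. It says that holomorphic slice charts are bi-Lipschitz for the reduced metric. The symplectic normal form gives bi-Lipschitz charts and the slice theorem gives holomorphic ones, but for (3) we need both properties at once. The proof is deferred to Section 5.

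In Section 3 we identify the $L^2$-complex with the intersection complex. Section 4 contains the Hodge theory. We first show that the $L^2$ Stokes theorem forces the Laplacian to respect types. We then follow harmonic forms through the blow-ups of F.~Kirwan \cite{Ki1} in order to compare with Saito's structure. Section 6 deals with vector bundles.

\section{K\"ahler quotients}

\subsection{The reduced metric}

Let $K$ be a compact Lie group and $G=K^\CC$. Let $G$ act holomorphically on a complex manifold $M$ which carries a $K$-invariant K\"ahler form with an equivariant moment map $\mu$. Replacing $M$ by its semistable locus, we assume that every orbit closure meets $\mu^{-1}(0)$. We use the following facts from \cite{HL}, \cite{Sj2} and \cite{SL}.

The space $X=\mu^{-1}(0)/K$ is a normal complex space, and there is a categorical quotient map $p:M\to X$. The closed orbits are those meeting $\mu^{-1}(0)$, and $G_m=K_m^\CC$ for $m\in\mu^{-1}(0)$. We call $X=M\git G$ a \emph{K\"ahler quotient} and always assume it to be connected. It is stratified by the conjugacy class of the stabilizer of the closed orbit. The principal stratum $X^\circ$ is smooth, dense and Zariski open, and it carries the \emph{reduced} K\"ahler metric. For a holomorphic function $f$ near $x\in X^\circ$, this metric satisfies
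\begin{equation}\label{cometric}
|df|(x)=|d(f\circ p)|(m)\qquad\text{for } m\in\mu^{-1}(0)\cap p^{-1}(x),
\end{equation}
and it is determined by this formula.

Two metrics $g,g'$ are \emph{quasi-isometric} if $C^{-1}g\le g'\le Cg$ for a constant $C$.

\begin{definition}
A metric for a compact K\"ahler quotient $X$ is admissible if it is a K\"ahler metric on a dense Zariski open subset $U\subset X^\circ$ which is quasi-isometric to the reduced metric.
\end{definition}

Every such $U$ also carries a complete K\"ahler metric. Indeed, $X$ is a K\"ahler space by \cite{HHL} and \cite{Va}. After resolving singularities, $U$ becomes the complement of an analytic set in a compact K\"ahler manifold, and such complements are complete K\"ahler \cite{Dem}.

We say that $X$ is a \emph{projective quotient} if $M$ is a smooth algebraic $G$-variety, $p$ is a good quotient in the algebraic sense and $X$ is projective. Every such good quotient is a K\"ahler quotient. To see this, use that $p$ is affine to embed $M$ as a closed $G$-subvariety of a vector bundle $\cO(\ell)\otimes W$ over a projective space containing $X$, with $W$ a unitary representation of $K$. The form $\ddb\log(1+|w|^2)$ plus a large multiple of the Fubini--Study form of the base is K\"ahler. Its moment map vanishes exactly at the shortest vectors of the closed orbits \cite{KN}.

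\subsection{Slices and flat models}

Let $m\in M$ have a closed orbit. Let $H=G_m$, let $L\subset H$ be a maximal compact subgroup, and let $N$ be the normal space to the orbit at $m$. By the holomorphic slice theorem \cite{HL}, \cite{Sj2}, there are germs of $L$-equivariant holomorphic maps $(N,0)\to (M,m)$ transversal to the orbit, and each of them induces an open embedding
\[ G\times_H S\hookrightarrow M. \]
Here $S\subset N$ is the preimage of a neighbourhood of $0$ in $N\git H$, and $S\git H$ is identified with a neighbourhood of $p(m)$ in $X$. We call this a \emph{slice chart}.

Choose an $L$-invariant Hermitian form on $N$. The zeros of its quadratic moment map are called \emph{minimal vectors}. Each fibre of $N\to N\git H$ contains exactly one $L$-orbit of them, and they are the shortest vectors of that fibre \cite{KN}. This makes $N\git H$ a K\"ahler quotient, and we refer to its reduced metric as the \emph{flat model}.

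\begin{theorem}\label{flat}
In every slice chart of a K\"ahler quotient, the reduced metric is quasi-isometric to the flat model near the centre of the chart.
\end{theorem}

The proof occupies Section 5.

\subsection{The Kirwan blow-up}\label{blowup}

Let $X$ be a projective quotient, and let $e(M)$ be the largest dimension of a stabilizer in $M$. The points with a stabilizer of this dimension form a closed smooth subvariety $Z_M$, and we put $Z=p(Z_M)$. In a slice chart centred on $Z$, write $N=N_0\oplus V$, where $N_0$ is the fixed space of the identity component $H^0$. Then $Z_M$ corresponds to $G\times_H N_0$, and
\begin{equation}\label{localX}
N\git H=(N_0\times V\git H^0)/\pi_0(H).
\end{equation}
The codimension of $Z$ at the centre is $c=\dim V\git H^0$. It is locally constant on $Z$.

If $Z=X$, then $c=0$ and the minimal vectors are the elements of $N_0$. In this case $X$ is an orbifold with charts $N_0/\pi_0(H)$, and the reduced metric is a smooth orbifold K\"ahler metric.

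If $Z\ne X$, then $c\geq1$ everywhere. Let $\tilde M$ be the blow-up of $M$ along $Z_M$, with the strict transform of $p^{-1}(Z)$ removed. It has a good quotient $\tilde X$, and the induced map $\pi:\tilde X\to X$ is projective and an isomorphism over $X\setminus Z$ (see \cite{Ki1}, \cite{Re}, \cite{ER}). Moreover $e(\tilde M)<e(M)$, because $H^0$ fixes no semistable point of $\PP(V)$. Thus $\tilde X$ is again a projective quotient.

Let $g$ and $\tilde g$ be reduced metrics for $X$ and $\tilde X$. We restrict them to a common dense Zariski open subset $U$ of the two principal strata and put $g_\eps=g+\eps\tilde g$ for $0<\eps\le1$. For a form $u$ and a metric $h$, let $D_h(u)$ denote the density $|u|^2_h\vol_h$.

\begin{lemma}\label{density}
There is a constant $C$, independent of $\eps$, such that the following holds.
\begin{enumerate}
\item $g\le C\tilde g$. In particular, $g_\eps$ is admissible for $\tilde X$.
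\item $D_{g_\eps}(u)\le C\bigl(D_g(u)+D_{\tilde g}(u)\bigr)$ for every form $u$.
\item Near a point where $Z$ has codimension $c$, we have $D_g(u)\le CD_{\tilde g}(u)$ for all forms $u$ of degree at most $c-1$.
\end{enumerate}
\end{lemma}

\begin{proof}
As $X$ is compact, we may work locally on $X$. Away from $Z$, the metrics $g$ and $\tilde g$ are locally quasi-isometric by Theorem \ref{flat}. Consider a chart \eqref{localX}. The flat model has K\"ahler form $\omega_0=\ddb(|z|^2+r^2)$, where $z\in N_0$ and $r$ is the length of the minimal vector in $V$. By Theorem \ref{flat}, $g$ is quasi-isometric to $\omega_0$.

On $N_0\times\Bl_0V$ take the K\"ahler form which equals $\ddb(|z|^2+|v|^2+\log|v|^2)$ off the exceptional divisor. There its moment map is $1+|v|^{-2}$ times the quadratic one. Its semistable locus is therefore the complement of the strict transform of $N_0$ times the nullcone, and its reduced form is $\omega_0+\eta$ with $\eta=\ddb\log r^2$. Slice charts of this $H$-manifold induce slice charts of $\tilde M$. Applying Theorem \ref{flat} to both, and using that $\pi$ is proper, we find that $\tilde g$ is quasi-isometric to $\omega_0+\eta$. Hence $g_\eps$ is quasi-isometric to $\omega_0+\eps\eta$, uniformly in $\eps$.

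The form $\eta$ annihilates $N_0$ and the complex radial direction, and
\[ \ddb r^2=r^2\bigl(\eta+i\,\partial\log r^2\wedge\db\log r^2\bigr). \]
So the eigenvalues of $\eta$ relative to $\omega_0$ are $r^{-2}$, with complex multiplicity $c-1$, and $0$. This proves (1). Expand $u$ in an orthonormal real coframe of eigenvectors. Replacing $\omega_0$ by $\omega_0+\eps\eta$ multiplies the density of a monomial with $j$ factors from the first eigenspace by
\[ (1+\eps r^{-2})^{c-1-j}. \]
This is monotone in $\eps$, which gives (2). It is at least $1$ for $j\le c-1$, which gives (3).
\end{proof}

\section{The $L^2$-complex}

\subsection{Square integrable forms}

Let $X$ be a K\"ahler quotient. For $W\subset X$ open, let $\cL_X(W)$ consist of the measurable complex forms $u$ on $W\cap X^\circ$ such that $u$ and its distributional derivative $du$ are square integrable near every point of $W$. This defines a complex of sheaves on $X$. By \eqref{cometric}, functions which are smooth in local embeddings of $X$ have locally bounded differential. Hence these sheaves are fine. For compact $X$, the hypercohomology of $\cL_X$ is therefore the $L^2$-cohomology $H^*_{(2)}(X^\circ)$.

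The complex depends only on the local quasi-isometry class of the metric. It is also unchanged if $X^\circ$ is replaced by a dense Zariski open subset $U$. Indeed, on the manifold $X^\circ$ there are cut-off functions which vanish near $X^\circ\setminus U$, tend to $1$ on $U$, and whose differentials tend to zero locally in $L^2$. An equation $du=v$ between $L^2$-forms therefore extends from $U$ to $X^\circ$. So all admissible metrics have the same $L^2$-complex.

We say that the \emph{$L^2$ Stokes theorem} holds if $\int d(u\wedge v)=0$ for all sections $u,v$ of $\cL_X$ with compact support in $X$.

\subsection{Cones}

Let $\Sigma$ be a possibly incomplete oriented Riemannian manifold of dimension $2c-1$. Let $C(\Sigma)$ be $(0,1)\times\Sigma$ with the metric $dr^2+r^2g_\Sigma$, and let $B$ be a Euclidean cube. We quote the following from \cite[\S\S2--4]{Ch1}.

\begin{proposition}[Cheeger]\label{cheeger}
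Taking the product with an interval does not change $L^2$-cohomology. If $H^*_{(2)}(\Sigma)$ is finite dimensional, then restriction to $\Sigma$ gives
\[ H^k_{(2)}(B\times C(\Sigma))=\begin{cases}H^k_{(2)}(\Sigma)&\text{if }k\le c-1,\\ 0&\text{if }k\ge c.\end{cases} \]
If moreover the $L^2$ Stokes theorem holds on $\Sigma$, then it holds on $B\times C(\Sigma)$ for forms vanishing near $r=1$ and near the boundary of $B$.
\end{proposition}

\subsection{Comparison with the intersection complex}

We normalize the intersection complex $\ICS_X$ so that it restricts to the constant sheaf $\CC$ in degree zero on $X^\circ$. It is obtained by adding the strata one at a time, applying $\tau_{\le c-1}Rj_*$ for a stratum of complex codimension $c$ \cite{GM}. An endomorphism of $\ICS_X$ is determined by its restriction to a dense open set.

\begin{proposition}\label{L2IC}
For every K\"ahler quotient we have $\cL_X\cong\ICS_X$, and the $L^2$ Stokes theorem holds.
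\end{proposition}

\begin{proof}
Both statements are local, the second by a partition of unity. We prove them near a point on a stratum of codimension $c$, for all K\"ahler quotients at once, by induction on $c$. The case $c=0$ is that of a manifold.

Let $c>0$. By Theorem \ref{flat} we may work with a flat model $N^H\times V\git H$, where now $V$ is the complement of $N^H$ in $N$. The minimal vectors form a real cone, so the principal stratum of $V\git H$ is the metric cone over a manifold $\Sigma$ of dimension $2c-1$. Away from the vertex, all strata of $V\git H$ have codimension less than $c$, so both statements hold there. Apply them to an annulus, which is quasi-isometric to the product of $\Sigma$ with an interval. It follows that $\Sigma$ satisfies the $L^2$ Stokes theorem, and that $H^*_{(2)}(\Sigma)$ is the intersection cohomology of the annulus. In particular, it is finite dimensional.

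Proposition \ref{cheeger} now gives the Stokes theorem near the stratum $N^H\times\{0\}$. It also shows that $\cL_X\cong\tau_{\le c-1}Rj_*j^*\cL_X$ there, where $j$ is the inclusion of the complement of the stratum.
\end{proof}

Let $X$ be compact, with an admissible metric. As $H^*_{(2)}(X^\circ)\cong\IH^*(X,\CC)$ is finite dimensional, $d$ has closed range. By the Stokes theorem, an $L^2$-form is orthogonal to this range exactly if it is coclosed. So each class has a unique representative in $\cH^*$. This proves part (1) of Theorem \ref{main}. It also shows that the pairing
\begin{equation}\label{pairing}
([\alpha],[\beta])\longmapsto\int\alpha\wedge\beta
\end{equation}
on $H^*_{(2)}(X^\circ)$ is well defined and nondegenerate, since the Hodge star preserves $\cH^*$.

\section{Harmonic forms and Hodge structures}

\subsection{The K\"ahler identities}

Let $(U,g)$ be a K\"ahler manifold with K\"ahler form $\omega$, and let $\delta$ be the formal adjoint of $d$. Assume the $L^2$ Stokes theorem in the form
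\begin{equation}\label{stokes}
\langle du,v\rangle=\langle u,\delta v\rangle\qquad\text{whenever }u,\,du,\,v,\,\delta v\in L^2.
\end{equation}
Then the maximal extensions of $d$ and $\delta$ are adjoint to each other. Hence $\Delta=d\delta+\delta d$ is self-adjoint and nonnegative on the domain of all $u$ for which $u$, $du$, $\delta u$, $d\delta u$ and $\delta du$ lie in $L^2$. Its kernel consists of the closed and coclosed $L^2$-forms.

The next proof approximates $g$ by complete K\"ahler metrics, a device used by Demailly \cite{Dem} and Ohsawa \cite{Oh}. We apply it to the resolvent rather than to harmonic forms, because the limit is then determined by an equation with a unique solution.

\begin{proposition}\label{identities}
Suppose that \eqref{stokes} holds and that $U$ carries some complete K\"ahler metric $g'$. Then $(1+\Delta)^{-1}$ preserves the type of forms and commutes with multiplication by $\omega$. The same is true of the orthogonal projection onto $\ker\Delta$.
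\end{proposition}

\begin{proof}
For $t>0$ the metric $g+tg'$ is complete and K\"ahler. Denote its K\"ahler form, norm and operators by a subscript $t$. The Laplacian $\Delta_t$ is essentially self-adjoint on compactly supported smooth forms. So $R_t=(1+\Delta_t)^{-1}$ preserves types and commutes with multiplication by $\omega_t$.

Let $f_t$ be smooth forms, supported in a fixed compact set, which converge uniformly to $f$ as $t\to0$. Put $u_t=R_tf_t$. By completeness,
\[ \|f_t\|_t^2=\|u_t\|_t^2+2\|du_t\|_t^2+2\|\delta_tu_t\|_t^2+\|d\delta_tu_t\|_t^2+\|\delta_tdu_t\|_t^2, \]
and the left side is bounded. Along a sequence $t\to0$, the five forms on the right therefore converge weakly in $L^2$ on compact subsets. The metrics converge smoothly on compact subsets. Hence the limits are $u$, $du$, $\delta u$, $d\delta u$ and $\delta du$ for one form $u$, and $u+d\delta u+\delta du=f$. By lower semicontinuity of norms, all five limits are square integrable for $g$. Thus $u$ lies in the domain of $\Delta$, and $u=(1+\Delta)^{-1}f$. As the limit does not depend on the sequence, $R_tf_t$ converges weakly to $(1+\Delta)^{-1}f$ on compact subsets.

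Take $f_t=f$ of pure type, and then $f_t=\omega_t\wedge f$. This proves the first assertion on compactly supported smooth forms, which are dense in $L^2$. The projection onto $\ker\Delta$ is a spectral projection of $(1+\Delta)^{-1}$, so it commutes with the same bounded operators.
\end{proof}

By Proposition \ref{L2IC} and Section 2.1, this applies to every admissible metric on a compact K\"ahler quotient. The space $\cH^*$ is therefore stable under the type projections, under multiplication by $\omega$ and under the adjoint of the latter. So it is a subrepresentation for the pointwise Lefschetz action of $\mathfrak{sl}_2$. This proves part (2) of Theorem \ref{main}.

Let $H^{p,q}_{(2)}(X^\circ)$ be the space of classes represented by closed $L^2$-forms of type $(p,q)$. It does not depend on the admissible metric. Since harmonic projection preserves types, we obtain the following.

\begin{corollary}\label{types}
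We have $H^k_{(2)}(X^\circ)=\bigoplus_{p+q=k}H^{p,q}_{(2)}(X^\circ)$. For every admissible metric, the harmonic representatives of the classes in $H^{p,q}_{(2)}(X^\circ)$ are exactly the elements of $\cH^{p,q}$.
\end{corollary}

\subsection{The main result}

For a projective variety, Saito's theory \cite{Sa} gives $\IH^k(X)$ a pure Hodge structure, whose components we denote by $\IH^{p,q}(X)$. We need one consequence of his decomposition theorem. If $\pi:\tilde X\to X$ is a birational morphism of projective varieties, there is a morphism
\[ \iota:\ICS_X\longrightarrow R\pi_*\ICS_{\tilde X} \]
which is the identity on a dense open set and underlies a morphism in the derived category of mixed Hodge modules. In particular, $\iota$ maps $\IH^{p,q}(X)$ into $\IH^{p,q}(\tilde X)$. From now on we identify intersection cohomology with $L^2$-cohomology by Proposition \ref{L2IC}.

\begin{lemma}\label{common}
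Let $\pi:\tilde X\to X$ be the Kirwan blow-up of Section \ref{blowup}. Every class $b\in\IH^*(X,\CC)$ is represented by a closed form $\beta$ on $U$ which is square integrable for both $g$ and $\tilde g$, and which represents $\iota(b)$ on $\tilde X$.
\end{lemma}

\begin{proof}
The complex $\pi_*\cL_{\tilde X}$ represents $R\pi_*\ICS_{\tilde X}$, as $\cL_{\tilde X}$ is fine. The intersection $\cA=\cL_X\cap\pi_*\cL_{\tilde X}$ is a complex of fine sheaves on $X$.

Let $\cA'\subset\pi_*\cL_{\tilde X}$ be the subcomplex of sections whose germs at points of $Z$ vanish in degrees at least $c$ and are closed in degree $c-1$. Lemma \ref{density}(3) shows that $\cA'\subset\cA$. The quotient $\pi_*\cL_{\tilde X}/\cA'$ is supported on $Z$ and has cohomology only in degrees at least $c$.

By \eqref{localX}, $X$ is locally along $Z$ a finite quotient of the product of a manifold with a cone of complex dimension $c$. So the stalks of $\ICS_X$ on $Z$ have cohomology only in degrees at most $c-1$. It follows that every morphism from $\ICS_X$ to $\pi_*\cL_{\tilde X}/\cA'$ vanishes, and $\iota$ factors as
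\[ \ICS_X\longrightarrow\cA'\subset\cA\subset\pi_*\cL_{\tilde X}. \]
The composite $\ICS_X\to\cA\subset\cL_X\cong\ICS_X$ is the identity, because this is so on a dense open set. As $\cA$ is fine, the image of $b$ in its hypercohomology is represented by a closed global section $\beta$. This form has the required properties.
\end{proof}

In view of Corollary \ref{types}, the following theorem is part (3) of Theorem \ref{main}.

\begin{theorem}\label{saito}
For every projective quotient $X=M\git G$ we have $\IH^{p,q}(X)=H^{p,q}_{(2)}(X^\circ)$.
\end{theorem}

\begin{proof}
Both sides define direct sum decompositions of the same finite dimensional space. So it suffices to show that a class $b\in\IH^{p,q}(X)$ has a closed $L^2$-representative of type $(p,q)$. We use induction on $e(M)$.

Suppose first that $Z=X$, which includes the case $e(M)=0$. Then $X$ is a compact K\"ahler orbifold, its intersection complex is the constant sheaf, and its Hodge structure is computed by smooth orbifold forms \cite{Ba}, \cite{St}. These are bounded, hence square integrable, and the claim follows.

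Now let $Z\neq X$, and choose $\beta$ as in Lemma \ref{common}. The metric $g_\eps$ is admissible for $\tilde X$. Let $h_\eps$ be the $g_\eps$-harmonic representative of $\iota(b)\in\IH^{p,q}(\tilde X)$. By induction and Corollary \ref{types}, it has type $(p,q)$. It also minimizes the norm in its class, so Lemma \ref{density}(2) gives
\[ \|h_\eps\|_{g_\eps}\le\|\beta\|_{g_\eps}\le C' \]
with $C'$ independent of $\eps$. Along a sequence $\eps\to0$, the forms $h_\eps$ converge weakly on compact subsets of $U$. The limit $h$ is closed, of type $(p,q)$ and square integrable for $g$.

It remains to see that $h$ represents $b$. Let $b'$ be a class of complementary degree, and represent it by a form $\beta'$ as in Lemma \ref{common}. The Stokes theorem on $\tilde X$ gives
\begin{equation}\label{test}
\int_U h_\eps\wedge\beta'=\int_U\beta\wedge\beta'.
\end{equation}
For a compact set $A\subset U$, the Cauchy--Schwarz inequality for $g_\eps$ and Lemma \ref{density}(2) give
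\[ \Bigl|\int_{U\setminus A}h_\eps\wedge\beta'\Bigr|^2\le C\,C'^2\int_{U\setminus A}\bigl(D_g(\beta')+D_{\tilde g}(\beta')\bigr). \]
The right side does not depend on $\eps$ and tends to zero as $A$ exhausts $U$. We may therefore pass to the limit in \eqref{test}, and obtain $\int h\wedge\beta'=\int\beta\wedge\beta'$. Since $b'$ was arbitrary and \eqref{pairing} is nondegenerate, $[h]=b$.
\end{proof}

\subsection{Application to quiver moduli}

Let $Q$ be an acyclic quiver with a slope stability condition. It is called \emph{generic} if the Euler form of $Q$ is symmetric on dimension vectors of equal slope. By A.~King \cite{Kg}, the moduli space $X$ of semistable representations of dimension vector $d$ is a projective quotient of an open subset of the vector space of representations. It is the K\"ahler quotient for the flat metric, with the moment map shifted by the stability parameter. If stable representations exist, they form the principal stratum.

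\begin{proof}[Proof of Corollary \ref{quiver}]
By \cite[Theorem 1.1]{MR}, the invariant $\DT_d$ is $\LL^{-n/2}$ times the class of $\IH^*(X)$ in the Grothendieck group of Hodge structures. By \cite[Corollary 1.2]{MR}, this class is a polynomial in $\LL$. As $\IH^k(X)$ is pure of weight $k$, there is no cancellation between different degrees. So $\IH^{p,q}(X)=0$ for $p\ne q$, and $\dim\IH^{p,p}(X)$ is the coefficient of $\LL^p$. Now apply Theorem \ref{main}(3).
\end{proof}

\section{Proof of Theorem \ref{flat}}

By \eqref{cometric}, the two metrics are computed at different points of the same $G$-orbit. We will show that these points differ by a bounded element of $G$, although $G$ does not act properly.

A \emph{potential} is a smooth, $K$-invariant, strictly plurisubharmonic function on a $K$-invariant open subset of a $G$-manifold. A point is \emph{critical} for a potential $\varphi$ if $d\varphi$ vanishes on the tangent space to its $G$-orbit. These are the zeros of the moment map for $\ddb\varphi$ which is defined by $\varphi$. For example, the minimal vectors are the critical points of $|v|^2$. Convergence of potentials always means $C^\infty$-convergence on a fixed neighbourhood, with a potential as the limit.

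\subsection{Passing to a slice}

\begin{lemma}\label{slice}
Consider a slice chart $G\times_HS$ with $L=K\cap H$, and put $o=[1,0]$. Let $\varphi_j\to\varphi$ be potentials near $o$, and assume that $o$ is critical for $\varphi$. Let $m_j\to o$, with $m_j$ critical for $\varphi_j$. Then for large $j$ there are $L$-invariant potentials $\psi_j\to\psi$ near $0\in N$ such that
\[ m_j=[\gamma_j,s_j],\qquad \gamma_j\to1,\quad s_j\to0, \]
and $s_j$ is critical for $\psi_j$ with respect to $H$.
\end{lemma}

\begin{proof}
Let $\mathfrak m$ be an $L$-invariant complement of $\mathfrak l$ in $\mathfrak k$. The map $(k,\xi,h)\mapsto ke^{i\xi}h$ from $K\times\mathfrak m\times H$ to $G$ is a submersion near $(1,0,1)$. Put $F(\xi,s)=\varphi([e^{i\xi},s])$, and define $F_j$ likewise. As $o$ is critical, $\partial_\xi F(0,0)=0$.

Use the holomorphic coordinates $(\zeta+i\xi,s)\mapsto[e^{\zeta+i\xi},s]$ near $o$, with $\zeta,\xi\in\mathfrak m$. We can write $e^{\zeta+i\xi}=ke^{i\xi'}h$, where $\xi'-\xi$ and $h-1$ vanish to second order. Hence $\varphi=F(\xi',hs)$ agrees with $F(\xi,s)$ up to terms of order three. Positivity of the Levi form of $\varphi$ at $o$ therefore says that the matrices
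\[ F_{\xi\xi}\qquad\text{and}\qquad F_{s\bar s}-F_{s\xi}F_{\xi\xi}^{-1}F_{\xi\bar s} \]
are positive definite at the origin.

By the implicit function theorem, $\partial_\xi F(\xi,s)=0$ has a unique small solution $\xi(s)$. The function $\psi(s)=F(\xi(s),s)$ is $L$-invariant, and its Levi form at $0$ is the second matrix above. So $\psi$ is a potential. For large $j$ the same construction applies to $F_j$ on a fixed neighbourhood, and gives maps $\xi_j\to\xi$ and potentials $\psi_j\to\psi$.

Write $m_j=[k_je^{i\theta_j},s_j]$ with $k_j\to1$, $\theta_j\to0$ in $\mathfrak m$ and $s_j\to0$. Since $m_j$ is critical, $\partial_\xi F_j$ vanishes at $(\theta_j,s_j)$, and $\partial_sF_j$ vanishes there on the tangent space of $Hs_j$. The first condition gives $\theta_j=\xi_j(s_j)$. It also gives $d\psi_j(s_j)=\partial_sF_j(\theta_j,s_j)$, so $s_j$ is critical by the second.
\end{proof}

\subsection{Critical points and minimal vectors}

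\begin{lemma}\label{bounded}
Let $N$ be a unitary representation of $K$, and let $\varphi_j\to\varphi$ be potentials near $0\in N$. Let $v_j\to0$, with $v_j$ critical for $\varphi_j$. After passing to a subsequence, there is a relatively compact sequence $g_j\in G$ such that $g_jv_j$ is minimal.
\end{lemma}

\begin{proof}
We use induction on $\dim K$. If $K$ is finite, every vector is minimal. Being critical or minimal depends only on the identity component, so we may assume that $K$ is connected. Write $N=N^K\oplus V$ and $v_j=(z_j,y_j)$. If $y_j=0$, then $v_j$ is minimal. So assume $r_j=|y_j|>0$, and rescale:
\[ \varphi_j'(y)=r_j^{-2}\bigl(\varphi_j(z_j,r_jy)-\varphi_j(z_j,0)\bigr). \]
As $V^K=0$, the function $\varphi_j(z_j,\cdot)$ has no linear term. Hence $\varphi'_j$ converges on compact subsets of $V$ to an invariant real quadratic form $q$. This form is the sum of a positive Hermitian form and the real part of a holomorphic quadratic form. Both are $K$-invariant, so the second is constant on $G$-orbits.

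Passing to a subsequence, $u_j=y_j/r_j$ converges to a unit vector $u$. It is critical for $q$, hence for the Hermitian part of $q$. By \cite{KN}, the orbit $Gu$ is closed and $H=G_u$ is the complexification of $L=K_u$. Since $u$ is not fixed, $\dim L<\dim K$.

Let $w_j$ be a minimal vector with the same image as $u_j$ in $V\git G$. Then $|w_j|\le1$, and we may assume that $w_j\to w$. The vector $w$ is minimal and has the same image as $u$, so $w=\gamma u$ for some $\gamma\in G$. The group $\gamma^{-1}K_w\gamma$ is maximal compact in $H$. Multiplying $\gamma$ by an element of $H$, we arrange that it equals $L$.

Choose a slice chart at $u$, given by $\sigma:S\to V$. Then $\gamma\sigma$ gives a slice chart at $w$. Apply Lemma \ref{slice} at $u$ to the potentials $\varphi'_j$, and at $w$ to the potential $|y|^2$. We obtain
\[ u_j=a_j\sigma(s_j),\qquad w_j=b_j\gamma\sigma(s'_j) \]
with $a_j,b_j\to1$. Here $s_j$ and $s'_j$ tend to $0$ and are critical for two convergent sequences of $L$-invariant potentials. By induction, along a subsequence there are relatively compact sequences $h_j,h'_j\in H$ such that $h_js_j$ and $h'_js'_j$ are minimal for one fixed $L$-invariant Hermitian form.

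These two minimal vectors have the same image in $S\git H$, because $S\git H$ embeds in $V\git G$. So $h'_js'_j=\ell_jh_js_j$ with $\ell_j\in L$. The elements
\[ g_j=b_j\,\gamma\, h_j'^{-1}\ell_jh_j\,a_j^{-1} \]
form a relatively compact sequence with $g_ju_j=w_j$. Thus $g_jv_j=(z_j,r_jw_j)$ is minimal.
\end{proof}

\subsection{Comparison of the metrics}

\begin{proof}[Proof of Theorem \ref{flat}]
Translating the chart by an element of $G$, we may assume that $o=[1,0]$ lies in $\mu^{-1}(0)$ and that $L=K\cap H$.

The orbit $Ko$ is isotropic, hence totally real. On a Stein tubular neighbourhood of it the K\"ahler form is exact, so it has a potential $\varphi$, made invariant by averaging. The moment map defined by $\varphi$ differs from $\mu$ by an invariant element of $\mathfrak k^*$ which vanishes on $\mathfrak l$. We remove this difference by adding to $\varphi$ a real linear combination of the pluriharmonic functions $[g,s]\mapsto\log|\chi(g)|$, where $\chi$ runs through characters of $G$ trivial on $H$. Then $\mu^{-1}(0)$ is the critical set of $\varphi$ near $o$.

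Suppose the theorem fails. Then there are points $x_j\in X^\circ$ tending to $p(o)$ at which the constant comparing the two metrics tends to infinity. As $X=\mu^{-1}(0)/K$, we can lift them to points $m_j\in\mu^{-1}(0)$ tending to $o$. By Lemma \ref{slice}, and by Lemma \ref{bounded} for the group $L$, a subsequence satisfies
\[ m_j=g_j\cdot[1,w_j], \]
with $g_j$ relatively compact and with $w_j\to0$ minimal in $N$.

Let $f$ be holomorphic near $x_j$ and put $\hat f=f\circ p$. Since $\hat f$ is invariant and the $g_j$ stay in a compact set, the norms of $d\hat f$ at $m_j$ and at $[1,w_j]$ are comparable, uniformly in $j$ and $f$. At $[1,w_j]$ the tangent space is the direct sum of $\mathfrak m^\CC$ and $N$, with uniformly bounded projections, and $d\hat f$ vanishes on $\mathfrak m^\CC$. So both norms are uniformly comparable to that of $d(\hat f|_S)$ at $w_j$. By \eqref{cometric}, the reduced metric and the flat model are uniformly comparable at the points $x_j$. This is a contradiction.
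\end{proof}

\section{The natural metric on moduli of vector bundles}

\subsection{Kuranishi charts}

Fix a smooth projective curve of genus at least two, with a K\"ahler form. The moduli space $X$ of semistable bundles of given rank and degree is a projective quotient $M\git G$. Here $M$ is a smooth open subset of a Quot scheme, which parametrizes bundles $E$ with a basis of $H^0(E(\ell))$ for a fixed large $\ell$, and $G$ is a general linear group. The principal stratum is the stable locus.

A polystable bundle $E$ has a Hermite--Einstein metric. For stable $E$, the tangent space to $X$ is the cokernel of $\db_E$ on $\End E$. The \emph{natural metric} is the quotient of the $L^2$-norm on $(0,1)$-forms. It is K\"ahler \cite{AB}.

Let $E$ be polystable, with a Hermite--Einstein metric. Put $H=\Aut E$, let $L$ be its unitary subgroup, and let $N$ be the space of harmonic $(0,1)$-forms with values in $\End E$. For $s\in N$, let $E_s$ be the bundle defined by $\db_s=\db_E+s$. An $L$-equivariant holomorphic frame of the spaces $H^0(E_s(\ell))$ defines an equivariant germ $(N,0)\to M$. It is transversal to the orbit, because the Kodaira--Spencer map is an isomorphism. So we obtain a slice chart in which $s$ represents $E_s$.

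\subsection{Admissibility}

The following proposition, together with Theorem \ref{main}, proves Corollary \ref{bundles}. Its proof is the analogue of Lemma \ref{slice} for the gauge group. Finite dimensional reductions of this kind are standard; compare \cite{Sz}.

\begin{proposition}
The natural metric is admissible.
\end{proposition}

\begin{proof}
By Theorem \ref{flat} and compactness, it suffices to compare the natural metric with the flat model near the centre of each chart above.

Let $\cM(\gamma,s)$ be Donaldson's functional \cite{Do} of $E_s$, evaluated on the metric obtained from the given one by a complex gauge transformation $\gamma$. It vanishes at $\gamma=1$ and is unchanged if $\gamma$ is multiplied on the left by a unitary transformation. It is stationary in $\gamma$ exactly when the given metric is Hermite--Einstein for $\gamma\cdot\db_s$. For $h\in H$ it satisfies the cocycle rule
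\[ \cM(\gamma h,s)=\cM(\gamma,hs)+\cM(h,s). \]
As $s$ is harmonic, the curvature of $\db_s$ differs from that of $E$ by a term quadratic in $s$. The component of this term along $\mathfrak l$ is the quadratic moment map of $N$. So we can normalize $\cM$ by a positive constant in such a way that $\cM(h,s)=\|hs\|^2-\|s\|^2$. Then
\[ \Phi(\gamma,s)=\|s\|^2+\cM(\gamma,s) \]
satisfies $\Phi(\gamma h,s)=\Phi(\gamma,hs)$.

Let $\xi$ range over the Hermitian endomorphisms of Sobolev class $W^{2,2}$ which are orthogonal to the Lie algebra $\mathfrak h$ of $H$. The linearization in $\xi$ of the equation $\partial_\xi\Phi(e^\xi,s)=0$ at the origin is a multiple of the Laplacian, which is invertible on the complement of $\mathfrak h$. So there is a unique small solution $\xi(s)$. It is smooth in $s$, equivariant, and of order $|s|^2$. The function
\[ \psi(s)=\Phi(e^{\xi(s)},s)=\|s\|^2+O(|s|^4) \]
is therefore an $L$-invariant potential near $0$. Suppose that $s$ is small and critical for $\psi$. Then $\Phi(\cdot,s)$ is stationary at $e^{\xi(s)}$ in the directions of $\xi$, of $H$ and of the unitary gauge group. These span all directions, so the given metric is Hermite--Einstein for $e^{\xi(s)}\cdot\db_s$.

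A stable point $x$ near $[E]$ corresponds to a closed $H$-orbit passing close to $0$. On the intersection of this orbit with a fixed small closed ball, $\psi$ attains its minimum at an interior point $s$. This point is critical, and it tends to $0$ as $x\to[E]$.

Represent a tangent vector at $x$ by $u\in N$. The transformations $e^{\pm\xi(s)}$ are uniformly bounded, so its natural norm is uniformly comparable to
\[ \inf_\zeta\|u+\db_s\zeta\|_{L^2}, \]
where $\zeta$ runs through the $W^{1,2}$-sections of $\End E$. Write $\zeta=\eta+\zeta'$ with $\eta\in\mathfrak h$ and $\zeta'\perp\mathfrak h$. Then $\db_s\eta=[s,\eta]$ lies in $N$. The map $(u',\zeta')\mapsto u'+\db_s\zeta'$ from $N\oplus\mathfrak h^\perp$ to the $L^2$-forms of type $(0,1)$ is an isomorphism for $s=0$, and hence is uniformly invertible for small $s$. So the natural norm is uniformly comparable to the quotient norm of $u$ in $N/[s,\mathfrak h]$.

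Finally, let $x_j\to[E]$ be any sequence of stable points, with corresponding critical points $s_j$. By Lemma \ref{bounded}, along a subsequence there is a relatively compact sequence $h_j\in H$ such that $w_j=h_js_j$ is minimal. The maps $h_j:N/[s_j,\mathfrak h]\to N/[w_j,\mathfrak h]$ and their inverses are uniformly bounded, and the quotient norm on the target is the flat model at $x_j$. So the constant comparing the two metrics cannot tend to infinity along any sequence converging to $[E]$.
\end{proof}

\end{document}
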